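\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Remark}{Remark}[section]
\newtheorem{Example}{Example}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\bE}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}

\begin{document}

\title{Uniformly convex bodies in spaces of finite cotype and sharp bounds
for sampling discretization of the uniform norm}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the unit ball of an $n$-dimensional normed space of cotype $q$
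contains, for every $r>q$, a uniformly convex body of power type $r$ which
carries at least a fraction $c^n$ of its volume. Here $c>0$ depends only on
$q$, $r$ and the cotype constant. This is an analog, for all finite cotypes, of
the Bourgain--Milman volume ratio theorem for cotype $2$, and it characterizes
the cotype index of a Banach space. We also find the sharp relation between the
number of points and the constant in discretization of the uniform norm: an
$N$-dimensional subspace of cotype $q$ needs at least $(N/e)\exp(cN/D^q)$
points for discretization with constant $D$. Further applications concern
concentration of measure, nonlinear measurements, almost disjointly supported
functions, and Remez-type inequalities.
\end{abstract}

{\it MSC classification:} Primary 46B07, 41A17; Secondary 46B09, 52A21, 65J05.

\section{Introduction}
\label{I}

In sampling discretization one estimates the norm of a function from a finite
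dimensional subspace by its values at finitely many points (see the survey
\cite{DKT}). For the uniform norm the required number of points may be linear
or exponential in the dimension, depending on the subspace. In this paper we
prove a structure theorem for normed spaces and use it to bound this number
from below. We start with the definitions. Throughout, $\Omega\subset\R^d$ is
compact and $\cC(\Omega)$ carries the uniform norm $\|\cdot\|_\infty$.

{\bf The Bernstein discretization problem.} Given a real or complex
$N$-dimensional subspace $X_N\subset\cC(\Omega)$ and $D\ge1$, find the least
number $m=m(X_N,D)$ of points $\xi^1,\dots,\xi^m\in\Omega$ for which
\begin{equation}\label{I1}
\|f\|_\infty\le D\max_{1\le j\le m}|f(\xi^j)|\qquad\forall f\in X_N.
\end{equation}

Clearly, $m(X_N,D)\ge N$. Two basic estimates are known.

\begin{Theorem}[see \cite{KKT}, \cite{DPTT}]\label{IT1}
One always has $m(X_N,2)\le C^N$ with an absolute constant $C$. If $X_N$ is
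spanned by $e^{ik_jx}$, $j=1,\dots,N$, where $k_1=1$, $k_{j+1}\ge bk_j$ and
$b>1$, then
$$
m(X_N,D)\ge (N/e)\exp\bigl(c(b)N/D^2\bigr).
$$
\end{Theorem}

Starting from these facts, Kosov and Temlyakov \cite{KT} considered the
following two problems and obtained upper bounds for the number of points.

{\bf Problem 1.} How many points can be saved by weakening the discretization
inequality, in particular by increasing $D$?

{\bf Problem 2.} Which subspaces can be discretized with a bounded $D$ and few
points?

We study the converse side of both problems. The relevant parameter is cotype.
Below, $\chi_1,\chi_2,\dots$ are independent symmetric random signs.

{\bf Cotype.} Let $2\le q<\infty$ and $\Gamma\ge1$. A normed space has cotype
$q$ with constant $\Gamma$ if every finite sequence of its elements satisfies
$$
\Bigl(\sum_i\|x_i\|^q\Bigr)^{1/q}\le\Gamma\,\bE\Bigl\|\sum_i\chi_ix_i\Bigr\|.
$$
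By the Maurey--Pisier theorem \cite{MP}, a Banach space has some finite cotype
unless it contains the spaces $\ell_\infty^k$ uniformly. The lacunary spaces in
Theorem~\ref{IT1} are uniformly isomorphic to $\ell_1^N$, so they have cotype $2$.

We call a compact convex origin-symmetric set with nonempty interior a
{\it body}. A body $P$ is the unit ball of a norm $\|\cdot\|_P$. Bourgain and
Milman \cite{BM87} proved that the unit ball $K$ of an $n$-dimensional space of
cotype $2$ contains an ellipsoid of volume at least $c(\Gamma)^n\vol K$. For
$q>2$ this is false, as $\ell_q^n$ shows. Our main result says what is true for
every $q$.

\begin{Theorem}\label{IT2}
Let $E$ be a real $n$-dimensional normed space of cotype $q$ with constant
$\Gamma$, and let $K$ be its unit ball.

{\rm (i)} For every $0<\theta<2/q$ there are a body $P\subset K$ and an
ellipsoid $\cE\supset P$ such that $\vol K\le V^n\vol P$, where
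$V=V(q,\Gamma,\theta)$, and
\begin{equation}\label{I2}
\|x\|\le\|x\|_{\cE}^{\theta}\,\|x\|_P^{1-\theta}\qquad\forall x\in E.
\end{equation}

{\rm (ii)} For every $q<r<\infty$ there is a body $Q\subset K$ such that
$\vol K\le V^n\vol Q$, where $V=V(q,\Gamma,r)$, and, with $r'=r/(r-1)$,
\begin{equation}\label{I3}
\Bigl(\frac{\|x+y\|_Q^r+\|x-y\|_Q^r}{2}\Bigr)^{1/r}
\le\bigl(\|x\|_Q^{r'}+\|y\|_Q^{r'}\bigr)^{1/r'}\qquad\forall x,y\in E.
\end{equation}
\end{Theorem}

Inequality (\ref{I3}) is Clarkson's inequality for $L_r$. It makes $Q$ uniformly
convex of power type $r$ and uniformly smooth of power type $r'$. The thresholds
$2/q$ and $q$ cannot be improved.

The model for (\ref{I2}) is H\"older's inequality
$\|f\|_q\le\|f\|_2^{2/q}\|f\|_\infty^{1-2/q}$. Inequalities of a similar form for
operators on $\cC(\Omega)$ are due to Pisier \cite{Pi86}, but Theorem~\ref{IT2}
assumes no lattice structure. A large subset cannot be replaced here by a large
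subspace: for $q>2$, Szarek and Tomczak-Jaegermann \cite{SzT} constructed spaces
of cotype $q$ in which all subspaces of proportional dimension contain
$\ell_1^k$ with large $k$.

Our main result on discretization is the following.

\begin{Theorem}\label{IT3}
There is an absolute constant $C$ such that, for every real or complex subspace
$X_N\subset\cC(\Omega)$ of cotype $q$ with constant $\Gamma$ and every $D\ge1$,
$$
m(X_N,D)\ge\frac Ne\exp\Bigl(\frac{N}{(AD)^q}\Bigr),
\qquad A:=Cq\,\Gamma\ln(2\Gamma).
$$
\end{Theorem}

For each $q$ the order $N/D^q$ is sharp in the whole range of $N$ and $D\ge2$
(Example~\ref{CE1}). The case $q=2$ contains the lower bound of Theorem~\ref{IT1}.

We compare this with earlier work. The results of Figiel, Lindenstrauss and
Milman \cite{FLM} give $\ln(2m)\ge cN^{2/q}/(\Gamma D)^2$, which has the right
order only for $q=2$. An argument of Maurey, published by Pisier \cite{Pi81},
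gives the order $N/D^q$ if the space is also $K$-convex. Combined with Pisier's
logarithmic bound for the $K$-convexity constant (see \cite{Pi89}), it gives in
general
$$
\ln(2m)\ge \frac{N}{(C\Gamma D\ln(2N))^q}.
$$
Whether finite cotype alone forces exponential growth of $m$ for a fixed $D$ is
known as Pisier's dichotomy problem. See \cite{FJ}, \cite{Bo}, \cite{ST} for
partial results and \cite{BM85} for the translation invariant setting. In
particular, Schechtman and Tomczak-Jaegermann \cite{ST} found in every
$N$-dimensional subspace of $\ell_\infty^m$ an almost isometric copy of
$\ell_\infty^k$ with $k$ of order $\sqrt N/(\ln m\ln\ln m)$. Theorem~\ref{IT3}
implies an affirmative answer to the dichotomy problem, and in addition it gives
the exact power of $D$. This power is lost if one argues through
$\ell_\infty^k$ subspaces (Example~\ref{CE2}).

In Section~\ref{A} we prove (\ref{I2}) with a small exponent $\theta$ which does
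not depend on the dimension. In Section~\ref{B} we deduce Theorem~\ref{IT3}. In
Section~\ref{U} we raise the exponent to any $\theta<2/q$ and prove
Theorem~\ref{IT2}. Section~\ref{Ap} contains applications. In Section~\ref{C} we
discuss sharpness and characterize the cotype index.

\section{A multiplicative inequality on a large part of the unit ball}
\label{A}

In Sections~\ref{A}--\ref{U}, $E=(\R^n,\|\cdot\|)$ has unit ball $K$. The polar
of a body $P$ is denoted by $P^\circ$, and its elements are regarded as linear
functionals. Ellipsoids are centered at the origin.

We write $E\in H(\theta,V)$ if there are a body $P$ and an ellipsoid
$\cE\supset P$ which satisfy (\ref{I2}) and $\vol K\le V^n\vol P$. Since
$\|x\|_\cE\le\|x\|_P$, we then have $P\subset K$, and (\ref{I2}) also holds for
all smaller exponents.

{\bf Condition $\mathrm C(k)$.} For all $x_1,\dots,x_k\in E$,
$$
\max_{\pm}\Bigl\|\sum_{i=1}^k\pm x_i\Bigr\|\ge2\min_i\|x_i\|.
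$$

The aim of this section is the following theorem.

\begin{Theorem}\label{AT1}
There is an absolute constant $V_0$ such that Condition $\mathrm C(k)$, $k\ge2$,
implies $E\in H(\theta,V_0)$ with $\theta=1/(25\log_2k)$.
\end{Theorem}

We first list the known results that we need. Let $\cN(S,B)$ be the least number
of translates of $B$ which cover $S$.

\begin{Theorem}[Pisier {\cite[Chapter 7]{Pi89}}]\label{AT2}
For every $b>1/2$ there is $C(b)$ with the following property. For every body
$K\subset\R^n$ there is an ellipsoid $\cE$ such that, for all $t\ge1$, each of
the numbers
$$
\cN(K,t\cE),\quad\cN(\cE,tK),\quad\cN(K^\circ,t\cE^\circ),\quad
\cN(\cE^\circ,tK^\circ)
$$
is at most $\exp(C(b)\,n\,t^{-1/b})$.
\end{Theorem}

\begin{Theorem}[Santal\'o; Bourgain and Milman \cite{BM87}]\label{AT3}
There is an absolute constant $C_0$ such that any two bodies
$K,P\subset\R^n$ satisfy
$$
\vol P\,\vol P^\circ\le C_0^n\vol K\,\vol K^\circ.
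$$
\end{Theorem}

\begin{Remark}\label{AR1}
For any bodies $S$ and $B$ there is a set $T\subset S$ with $\#T\le\cN(S,B)$ and
$S\subset T+2B$. If $\#T=1$, then $S\subset 2B$ by symmetry and convexity. In
that case we always take $T=\{0\}$.
\end{Remark}

For the rest of this section, $\cE$ is the ellipsoid of Theorem~\ref{AT2} with
$b=1$, and $|x|:=\|x\|_\cE$. Every body $B$ satisfies $\cN(B,tB)\le(1+2/t)^n$.
Hence, for an absolute constant $C_1$ and all $t>0$,
\begin{equation}\label{A1}
\max\bigl\{\cN(K,t\cE),\ \cN(\cE,tK),\ \cN(K^\circ,t\cE^\circ)\bigr\}
\le e^{C_1n/t}.
\end{equation}
Put $\gamma(S):=\int_Se^{-n|x|^2/2}\,dx$. If the $|\cdot|$-distance between
compact sets $S$ and $S'$ is at least $\rho\ge0$, then
\begin{equation}\label{A2}
\gamma(S)\gamma(S')\le e^{-n\rho^2/4}\,\gamma\Bigl(\frac{S+S'}2\Bigr)^2.
\end{equation}
This well-known inequality (cf.\ \cite{Ma}) follows from the Pr\'ekopa--Leindler
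inequality and the identity
$|\frac{x+y}2|^2=\frac12|x|^2+\frac12|y|^2-\frac14|x-y|^2$.

The next lemma is the main step. Either a given small family of functionals can
be made uniformly small at little cost in measure, or $3K$ contains a
parallelepiped with many long edges. We build the parallelepiped by repeated
intersections with translates, as in the proof of Szemer\'edi's cube lemma.

\begin{Lemma}\label{AL1}
Let $P\subset K$ be a body, let $T\subset K^\circ$ be a finite set with
$\#T\ge2$, let $\e>0$, and let $s\ge2/\e$ be an integer. Put
$$
P':=\{x\in P:\ |t(x)|\le\e\ \ \forall t\in T\}.
$$
Then at least one of the following holds, where $C_2$ is an absolute constant:

{\rm (a)} $\gamma(P')\ge\exp\bigl(-C_2s^2\sqrt{n\ln\#T}\bigr)\gamma(P)$;

{\rm (b)} there are $v_1,\dots,v_s$ with $\|v_i\|\ge\e/2$ and
$\max_\pm\|\sum_i\pm v_i\|\le3$.
\end{Lemma}

\begin{proof}
Set $\rho:=2\sqrt{\ln(16\#T)/n}$. By (\ref{A1}), $\rho\cE$ is covered by
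$M\le e^{C_1n\rho s}$ sets of the form $v+s^{-1}K$. We have
$$
s\ln(4M)\le s\ln4+2C_1s^2\sqrt{n\ln(16\#T)}\le C_2s^2\sqrt{n\ln\#T}.
$$
Suppose that (a) fails. Then $\gamma(P')\le(4M)^{-s}\gamma(P)$. We construct
bodies $P=P_0\supset P_1\supset\dots\supset P_s$ and vectors $v_i$ such that
\begin{equation}\label{A3}
\gamma(P_i)\ge\frac{\gamma(P_{i-1})}{4M},\qquad \|v_i\|\ge\frac\e2,\qquad
P_i\pm\frac{v_i}2\subset P_{i-1}+\frac1{2s}K.
\end{equation}

Let $P_{i-1}$ be given, $i\le s$, and put $g:=\gamma(P_{i-1})$. Then
$\gamma(P')\le g/4$. The set $P_{i-1}\setminus P'$ is covered by the half-spaces
$\{\pm t\ge\e\}$, $t\in T$. By symmetry, there is $t\in T$ for which
$$
U:=\{x\in P_{i-1}:\ t(x)\ge\e\}\quad\text{satisfies}\quad
\gamma(U)\ge\frac g{4\#T}.
$$
Let $U'$ be the set of points of $P_{i-1}$ at $|\cdot|$-distance at least $\rho$
from $U$. Since $(U+U')/2\subset P_{i-1}$, inequality (\ref{A2}) gives
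$\gamma(U')\le g/4$. The set $Y:=\{y\in P_{i-1}:t(y)\le0\}$ has measure $g/2$.
Thus $\gamma(Y\setminus U')\ge g/4$.

For $y\in Y\setminus U'$ there is $z\in U$ with $z-y\in\rho\cE$. Hence
$y+v\in U+s^{-1}K$ for one of the $M$ centers $v$. Therefore, for some center
$v_i$, the compact convex set
$$
S:=Y\cap(U+s^{-1}K-v_i)
$$
has $\gamma(S)\ge g/(4M)$. For any $y\in S$ we get
$$
\|v_i\|\ge t(y+v_i)-t(y)\ge\e-1/s\ge\e/2.
$$

Define $P_i:=(S-S)/2$. This is a body contained in $P_{i-1}$, and
$\gamma(P_i)\ge\gamma(S)$ by (\ref{A2}) with $S'=-S$ and zero distance. Also,
$$
P_i+\frac{v_i}2=\frac{(S+v_i)-S}2\subset P_{i-1}+\frac1{2s}K.
$$
The inclusion for $-v_i$ follows by symmetry. This proves (\ref{A3}).

Now start from $0\in P_s$ and apply the inclusions in (\ref{A3}) for
$i=s,\dots,1$. For every choice of signs we obtain
$\frac12\sum_i\pm v_i\in P+\frac12K\subset\frac32K$. So (b) holds.
\end{proof}

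{\bf Proof of Theorem~\ref{AT1}.}
We use the blocking argument of James \cite{J}. Split $k^j$ vectors into groups
of $k$ and replace each group by its largest signed sum. By induction on $j$,
\begin{equation}\label{A4}
\max_\pm\Bigl\|\sum_{i=1}^{k^j}\pm x_i\Bigr\|\ge2^j\min_i\|x_i\|.
\end{equation}
For $j\ge1$ put $\e_j:=2^{-j}$ and $s_j:=k^{j+3}\ge2/\e_j$. By (\ref{A4}), any
$s_j$ vectors of norm at least $\e_j/2$ have a signed sum of norm at least $4$.
So alternative (b) of Lemma~\ref{AL1} is impossible for these parameters.

By (\ref{A1}) and Remark~\ref{AR1}, there are sets $T_j\subset K^\circ$ with
\begin{equation}\label{A5}
K^\circ\subset T_j+s_j^6\cE^\circ,\qquad \ln\#T_j\le2C_1ns_j^{-6}.
\end{equation}
All but finitely many of them equal $\{0\}$. Define the body
$$
P:=\{x\in K\cap\cE:\ |t(x)|\le2^{-j}\ \ \forall t\in T_j,\ \forall j\ge1\}.
$$
Starting from $K\cap\cE$, we apply Lemma~\ref{AL1} successively to the sets
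$T_j\ne\{0\}$. This gives
$$
\gamma(P)\ge\exp\Bigl(-C_2\sqrt{2C_1}\,n\sum_{j\ge1}s_j^{-1}\Bigr)
\gamma(K\cap\cE)\ge e^{-C_3n}\gamma(K\cap\cE)
$$
with an absolute constant $C_3$. On $\cE$ the density of $\gamma$ lies between
$e^{-n/2}$ and $1$. By the Brunn--Minkowski inequality,
$\vol(K\cap(z+\cE))\le\vol(K\cap\cE)$ for all $z$. Hence (\ref{A1}) gives
$\vol K\le e^{C_1n}\vol(K\cap\cE)$. Altogether,
$$
\vol K\le e^{(C_1+C_3+1/2)n}\vol P.
$$

Let $x\in P$, $x\ne0$, and choose $j\ge0$ with
$k^{-25(j+1)}<|x|\le k^{-25j}$. If $j\ge1$, then $s_j^6\le k^{24j}$, and
(\ref{A5}) yields
$$
\|x\|\le2^{-j}+k^{24j}|x|\le2^{1-j}.
$$
The bound $\|x\|\le 2^{1-j}$ also holds for $j=0$. Since $k^{25\theta}=2$, we
get $\|x\|\le4|x|^\theta$ on $P$. By homogeneity,
$\|x\|\le4|x|^\theta\|x\|_P^{1-\theta}$ on $E$. The pair $P/4$, $\cE/4$ has the
required properties. \qed

\section{Discretization of the uniform norm under the cotype assumption}
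\label{B}

In this section we prove Theorem~\ref{IT3}. We estimate
$\bE\|\sum_i\chi_it_i\|_{P^\circ}$ for $t_i\in K^\circ$ in two ways. Cotype
gives an upper bound, and discretization with few points gives a lower bound.

The first lemma replaces $K$-convexity. The use of Bernstein's inequality in its
proof is taken from a standard proof of Pisier's bound for the Rademacher
projection (see \cite{BM87}, \cite{Pi89}). Inequality (\ref{I2}) is what removes
the dimension from the estimate.

\begin{Lemma}\label{BL1}
Let $P\subset\cE$ satisfy {\rm(\ref{I2})} and let $t_1,\dots,t_l\in K^\circ$.
There are $x_1,\dots,x_l\in K$ such that
\begin{equation}\label{B1}
\sum_{i=1}^l\|x_i\|\ge\bE\Bigl\|\sum_{i=1}^l\chi_it_i\Bigr\|_{P^\circ}
\end{equation}
and, for every $\delta\in(0,1)$,
\begin{equation}\label{B2}
\bE\Bigl\|\sum_{i=1}^l\omega_i\chi_ix_i\Bigr\|\le8\kappa,
\qquad\kappa:=1+\frac1{\theta\ln(1/\delta)}.
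\end{equation}
Here the $\omega_i$ are $\{0,1\}$-valued with mean $\delta$, independent of each
other and of the signs.
\end{Lemma}

\begin{proof}
For $z\in\{-1,1\}^l$ choose a point $F(z)\in P$ at which $\sum_iz_it_i$ attains
its maximum on $P$. Expand
$$
F(z)=\sum_{S\subset\{1,\dots,l\}}\widehat F(S)z^S,\qquad z^S:=\prod_{i\in S}z_i.
$$
This formula extends $F$ to $[-1,1]^l$, and by convexity the extension takes
values in $P$. By Parseval's identity, $\sum_S\|\widehat F(S)\|_\cE^2\le1$. Put
$x_i:=\widehat F(\{i\})=\bE\chi_iF(\chi)\in P\subset K$. Then
$\sum_it_i(x_i)$ equals the right side of (\ref{B1}), which proves (\ref{B1}).

Bernstein's inequality states that $|p'(0)|\le h\max_{[-1,1]}|p|$ for polynomials
$p$ of degree at most $h$. By the Hahn--Banach theorem, there is a signed measure
$\sigma_h$ on $[-1,1]$ of total variation at most $h$ with
$\int p\,d\sigma_h=p'(0)$ for all such $p$. Let $\zeta_i:=\omega_i\chi_i$ and
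$$
G:=\sum_i\zeta_ix_i,\qquad G_h:=\int F(u\zeta)\,d\sigma_h(u).
$$
Then $\|G_h\|\le\|G_h\|_P\le h$ and
$$
G_h-G=\sum_{\#S>h}\widehat F(S)\,\zeta^S\int u^{\#S}\,d\sigma_h(u).
$$
In particular, $G_h=G$ for $h\ge l$. The variables $\zeta^S$ are orthogonal, and
$\bE(\zeta^S)^2=\delta^{\#S}$. Hence $\bE\|G_h-G\|_\cE^2\le h^2\delta^h$. It
follows that
$$
\|G_{2h}-G_h\|_P\le3h,\qquad\bE\|G_{2h}-G_h\|_\cE\le3h\delta^{h/2}.
$$
By (\ref{I2}) and Jensen's inequality,
$\bE\|G_{2h}-G_h\|\le3h\delta^{\theta h/2}$. Take
$h_0:=\lceil2/(\theta\ln(1/\delta))\rceil\le2\kappa$ and sum over $h=2^jh_0$:
$$
\bE\|G\|\le h_0+3h_0\sum_{j\ge0}2^je^{-2^j}\le4h_0\le8\kappa.
$$
The lemma is proved.
\end{proof}

\begin{Proposition}\label{BP1}
Let $E$ have cotype $q$ with constant $\Gamma$. There is a body $P_0\subset K$
with $\vol K\le V_0^n\vol P_0$ such that, for all $l$ and all
$t_1,\dots,t_l\in K^\circ$,
\begin{equation}\label{B3}
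\bE\Bigl\|\sum_{i=1}^l\chi_it_i\Bigr\|_{P_0^\circ}\le\tau\,l^{1-1/q},
\qquad\tau:=Cq\,\Gamma\ln(2\Gamma),
\end{equation}
where $C$ is an absolute constant.
\end{Proposition}

\begin{proof}
Condition $\mathrm C(k)$ holds with $k=\lceil(2\Gamma)^q\rceil$. Let $P_0$ be the
body given by Theorem~\ref{AT1}, and apply Lemma~\ref{BL1} with $\delta=1/2$.
Then $\kappa\le Cq\ln(2\Gamma)$. Averaging over the $\omega_i$ inside the norm in
(\ref{B2}) gives $\bE\|\sum_i\chi_ix_i\|\le16\kappa$. By H\"older's inequality
and cotype, $\sum_i\|x_i\|\le16\kappa\Gamma l^{1-1/q}$. It remains to use
(\ref{B1}).
\end{proof}

The next lemma is due to Maurey \cite{Pi81}. We recall its short proof.

\begin{Lemma}\label{BL2}
Let $T$ be a finite set and let $W$ be a body. Suppose that
$\bE\|\sum_{i=1}^l\chi_it_i\|_W\le al$ for all $t_1,\dots,t_l\in T$. Then
$$
\cN(\conv T,2aW)\le\binom{\#T+l-1}{l}\le(\#T)^l.
$$
\end{Lemma}

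\begin{proof}
Given $w\in\conv T$, let $t_1,\dots,t_l$ be independent random elements of $T$
with mean $w$. By symmetrization, $\bE\|w-l^{-1}\sum_it_i\|_W\le2a$. So the
averages of $l$ elements of $T$ form a $2a$-net for $\conv T$.
\end{proof}

We regard $X_N$ as a real space of dimension $n=N$ or $n=2N$. For $m\ge N$ we
write
\begin{equation}\label{B4}
L:=\frac N{\ln(em/N)}.
\end{equation}

\begin{Lemma}\label{BL3}
Let $E$ be the space $X_N$ equipped with a norm such that
$$
\max_{1\le j\le m}|f(\xi^j)|\le\|f\|\le D\max_{1\le j\le m}|f(\xi^j)|.
$$
Let $P$ be a body with $\vol K\le V_0^n\vol P$. Then for every integer
$1\le l<L/9$ there are $t_1,\dots,t_l\in K^\circ$ with
$$
\bE\Bigl\|\sum_{i=1}^l\chi_it_i\Bigr\|_{P^\circ}\ge\frac{a_0l}D,
\qquad a_0:=\frac1{8C_0V_0}.
$$
\end{Lemma}

\begin{proof}
Let $T\subset K^\circ$ consist of the functionals $\pm\operatorname{Re}f(\xi^j)$
and $\pm\operatorname{Im}f(\xi^j)$. Then $\#T\le4m$ and
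$K^\circ\subset2D\conv T$. Suppose that the conclusion fails. By Lemma~\ref{BL2},
$K^\circ$ is covered by $\binom{4m+l}l$ translates of $4a_0P^\circ$. By
Theorem~\ref{AT3}, $\vol(4a_0P^\circ)\le2^{-n}\vol K^\circ$. Since $l<N\le m$, we
obtain
$$
2^N\le\binom{4m+l}l\le(5em/l)^l.
$$
We take logarithms and use $\ln u\le\sqrt u$ and $l<L/9\le N/9$:
$$
N\ln2\le l\ln\frac{5em}N+l\ln\frac Nl\le3l\ln\frac{em}N+\sqrt{lN}<\frac{2N}3.
$$
This is a contradiction.
\end{proof}

{\bf Proof of Theorem~\ref{IT3}.}
Suppose that (\ref{I1}) holds. Apply Proposition~\ref{BP1} to
$E=(X_N,\|\cdot\|_\infty)$, and then Lemma~\ref{BL3} with $P=P_0$. Every integer
$1\le l<L/9$ satisfies $l\le(\tau D/a_0)^q$. Therefore
$$
L\le9\bigl((\tau D/a_0)^q+1\bigr)\le(AD)^q,
$$
provided that the absolute constant in $A$ is large enough. By (\ref{B4}), this
is the required bound. \qed

\section{The optimal exponent and uniformly convex bodies}
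\label{U}

{\bf 1. Proof of Theorem~\ref{IT2}\,(i).}
We work in the dual space. We alternately enlarge $K^\circ$ by means of
(\ref{B3}) and improve the ellipsoid by means of Theorem~\ref{AT2}.

Fix $0<a<1/q$ and $1/2<b_0\le1$ with $a/b_0>\theta$. In this proof $C$ denotes
constants which depend only on $q$, $\Gamma$, $a$, $b_0$ and the number of
iterations. That number will depend only on $a$, $b_0$ and $\theta$.

Call a set $S$ {\it small} if $\cN(S,K^\circ)\le e^{Cn}$. The sum of two small
sets is small. So is a dilate of a small set by a factor $C$, and so is any set
covered by $e^{Cn}$ translates of a small set. Let $P_0$ be the body of
Proposition~\ref{BP1}. Then $P_0^\circ$ is small. Indeed,
$K^\circ\subset P_0^\circ$, so by Theorem~\ref{AT3}
$$
\cN(P_0^\circ,K^\circ)\le
\frac{\vol(P_0^\circ+\frac12K^\circ)}{\vol(\frac12K^\circ)}\le(3C_0V_0)^n.
$$

Call $b\in(0,1]$ {\it admissible} if there is a small ellipsoid $B$ with
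\begin{equation}\label{U1}
\ln\cN(K^\circ,s^bB)\le Cn/s\qquad\forall s\ge1.
\end{equation}
By Theorem~\ref{AT2}, $b_0$ is admissible.

{\it Step 1. If $B$ is a small ellipsoid satisfying {\rm(\ref{U1})}, then there
is a small body $W\supset B$ such that}
\begin{equation}\label{U2}
K^\circ\subset u^{-a}W+4u^bB\qquad\forall u\ge1.
\end{equation}

By Remark~\ref{AR1}, there are sets $T_j\subset K^\circ$, $j\ge0$, with
$$
K^\circ\subset T_j+2^{1+jb}B,\qquad\ln\#T_j\le Cn2^{-j}.
$$
Let $J$ be the finite set of those $j$ for which $\#T_j\ge2$. For the other
indices $T_j=\{0\}$. Put
$$
W:=B+\sum_{j\in J}2^{ja}\conv\bigl(T_j\cup(-T_j)\bigr).
$$
Then $T_j\subset2^{-ja}W$ for all $j$. Choosing $j$ with $u\le2^j<2u$, we obtain
(\ref{U2}).

To see that $W$ is small, fix $\beta\in(aq,1)$ and let
$l_j:=\lceil2^{j\beta}\rceil$. By (\ref{B3}) and Lemma~\ref{BL2}, the $j$-th
summand is covered by $(2\#T_j)^{l_j}$ translates of
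$2\tau2^{-j(\beta/q-a)}P_0^\circ$. The sum of these dilation factors is at most
$C$, and
$$
\sum_{j\in J}l_j\ln(2\#T_j)\le Cn\sum_{j\ge0}2^{-j(1-\beta)}\le Cn.
$$
So $W$ is covered by $e^{Cn}$ translates of the small set $B+CP_0^\circ$.

{\it Step 2. If $b$ is admissible, then so is $b':=b_0b/(a+b)$.}

Apply Theorem~\ref{AT2} with the exponent $b_0$ to the body $W$ of Step 1. We get
an ellipsoid $B'$ with $\cN(B',W)\le e^{Cn}$ and
$\ln\cN(W,s^{b_0}B')\le Cn/s$ for $s\ge1$. In particular, $B'$ is small. Let
$B''$ be the ellipsoid whose squared support function is the sum of the squared
support functions of $B$ and $B'$. Then $B\cup B'\subset B''\subset B+B'$, so
$B''$ is small.

By (\ref{U2}), $K^\circ$ is covered by $e^{Cn/s}$ translates of
$(u^{-a}s^{b_0}+4u^b)B''$. For $u=s^{b_0/(a+b)}$ this set equals $5s^{b'}B''$.
Hence (\ref{U1}) holds for $b'$ and the ellipsoid $5B''$.

{\it Step 3. Iteration and duality.}

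We have $1/b'=1/b_0+(a/b_0)(1/b)$ and $a<b_0$. So the iterates of $b\mapsto b'$,
started at $b_0$, converge to $b_0-a$. Along them $a/(a+b)$ tends to
$a/b_0>\theta$. After finitely many steps we reach an admissible $b$ with
$\theta_1:=a/(a+b)\ge\theta$. Take $B$ and $W$ from Step 1 for this $b$. In terms
of support functions, (\ref{U2}) reads
$$
\|x\|\le u^{-a}\|x\|_{W^\circ}+4u^b\|x\|_{B^\circ}\qquad\forall u\ge1.
$$
Since $B\subset W$, for $x\ne0$ we may take
$u=(\|x\|_{W^\circ}/\|x\|_{B^\circ})^{1/(a+b)}\ge1$. This gives
$$
\|x\|\le5\|x\|_{B^\circ}^{\theta_1}\|x\|_{W^\circ}^{1-\theta_1}.
$$
Thus $P:=W^\circ/5$ and $\cE:=B^\circ/5\supset P$ satisfy (\ref{I2}). Finally,
$\vol W\le e^{Cn}\vol K^\circ$ because $W$ is small, and Theorem~\ref{AT3} gives
$\vol K\le C^n\vol P$. \qed

\medskip
{\bf 2. Proof of Theorem~\ref{IT2}\,(ii).}
Choose $\theta\in(2/r,2/q)$ and combine part (i) with the following lemma.

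\begin{Lemma}\label{UL1}
Let $E\in H(\theta,V)$ and $0<2/r<\theta\le1$. Then there is a body $Q\subset K$
which satisfies {\rm(\ref{I3})} and $\vol K\le(C(r,\theta)V)^n\vol Q$.
\end{Lemma}

\begin{proof}
We use standard properties of complex interpolation
\cite[Chapters 4, 5]{BL}. Let $Z_0$ and $Z_1$ be $\mathbb C^n$ with the norms
$$
\|x+iy\|_{Z_0}:=\max_\phi\|x\cos\phi+y\sin\phi\|_P,\qquad
\|x+iy\|_{Z_1}:=(\|x\|_\cE^2+\|y\|_\cE^2)^{1/2}.
$$
Put $\lambda:=2/r$ and $Z:=[Z_0,Z_1]_\lambda$. The map $(z,w)\mapsto(z+w,z-w)$
has norm $1$ from $\ell_1^2(Z_0)$ to $\ell_\infty^2(Z_0)$ and norm $\sqrt2$ on
$\ell_2^2(Z_1)$. Hence its norm from $\ell_{r'}^2(Z)$ to $\ell_r^2(Z)$ is at most
$2^{1/r}$. So the norm of $Z$ satisfies (\ref{I3}). For real $x$ we also have
$$
\|x\|_Z\le\|x\|_P^{1-\lambda}\|x\|_\cE^\lambda\le\|x\|_P.
$$

By the three lines theorem and duality, for all $z$ and all $t>0$,
$$
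\min_{z=z_0+z_1}\bigl(\|z_0\|_{Z_0}+t\|z_1\|_{Z_1}\bigr)\le t^\lambda\|z\|_Z.
$$
Let $x$ be real with $\|x\|_Z\le1$. Taking $t=2^j$ and passing to real parts, we
find $y_j$, $j\ge0$, with
$$
\|y_j\|_P\le2^{j\lambda},\qquad\|x-y_j\|_\cE\le2^{-j(1-\lambda)}.
$$
Then $y_j\to x$ and $\|y_0\|\le1$. By (\ref{I2}),
$$
\|y_{j+1}-y_j\|\le3\cdot2^{-j(1-\lambda)\theta}\,2^{j\lambda(1-\theta)}
=3\cdot2^{-j(\theta-\lambda)}.
$$
Summation gives $\|x\|\le C:=C(r,\theta)$. The body
$Q:=\{x\in\R^n:\|x\|_Z\le1/C\}$ satisfies (\ref{I3}) and $P/C\subset Q\subset K$.
\end{proof}

\section{Applications}
\label{Ap}

{\bf 1. Concentration and nonlinear measurements.}
Gromov and Milman \cite{GM} proved exponential concentration of measure for
uniformly convex spaces. Theorem~\ref{IT2} carries it over to all spaces of
finite cotype. As a result, the exponential lower bound persists when point
evaluations are replaced by arbitrary Lipschitz functionals, even if they only
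have to distinguish elements which are far apart.

\begin{Theorem}\label{PT1}
Suppose that the unit ball $K$ of a real $n$-dimensional space contains a body
$Q$ satisfying {\rm(\ref{I3})} and $\vol K\le V^n\vol Q$. By
Theorem~\ref{IT2}, this holds with $V=V(q,\Gamma,r)$ if the space has cotype
$q<r$ with constant $\Gamma$. Let $\nu$ be the normalized Lebesgue measure on
$Q$, and let $\e>0$.

{\rm (i)} If $\varphi:K\to\R$ is $1$-Lipschitz with respect to $\|\cdot\|$ and
$M$ is its $\nu$-median, then
$$
\nu\{|\varphi-M|\ge\e\}\le4\exp\bigl(-(2n/r)(\e/2)^r\bigr).
$$

{\rm (ii)} Let $\varphi_1,\dots,\varphi_m:K\to\R$ be $1$-Lipschitz. Suppose that
$\max_j|\varphi_j(x)-\varphi_j(y)|\ge\e$ whenever $\|x-y\|\ge1/(2V)$. Then
$$
m\ge\tfrac18\exp\bigl((2n/r)(\e/4)^r\bigr).
$$
\end{Theorem}

\begin{proof}
For (i) we follow \cite{ABV}. Put $S:=Q\cap\{\varphi\le M\}$ and
$S':=Q\cap\{\varphi\ge M+\e\}$, and assume that $S'$ is nonempty. For $x\in S$
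and $y\in S'$ we have $\|x-y\|_Q\ge\|x-y\|\ge\e$. So (\ref{I3}) gives
$\|(x+y)/2\|_Q^r\le1-(\e/2)^r$. By the Brunn--Minkowski inequality,
$$
\nu(S)\nu(S')\le\bigl(1-(\e/2)^r\bigr)^{2n/r}.
$$
Since $\nu(S)\ge1/2$, this bounds the upper tail. The lower tail is treated in
the same way.

For (ii), let $G\subset Q$ be the set where every $\varphi_j$ differs from its
median by less than $\e/2$. Its diameter is at most $1/(2V)$. Hence
$\nu(G)\le(2V)^{-n}\vol K/\vol Q\le1/2$. By (i),
$1/2\le4m\exp(-(2n/r)(\e/4)^r)$.
\end{proof}

{\bf 2. Almost disjointly supported functions.}
The next theorem gives a necessary condition in Problem 2 for an arbitrary
subspace. The exponent $1/2$ in it is optimal.

\begin{Theorem}\label{PT2}
There are absolute constants $c,C>0$ with the following property. Let $X_N$
satisfy {\rm(\ref{I1})}, let $L=N/\ln(em/N)$, and let $0<\eta<1/2$. Then there
are $k\ge c\eta L^{1/2-\eta}$ functions $f_1,\dots,f_k\in X_N$ such that
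$$
\|f_i\|_\infty=1,\qquad\sum_{i=1}^k|f_i(\xi)|\le\frac{CD}\eta
\quad\forall\xi\in\Omega.
$$
\end{Theorem}

We use the following known result.

\begin{Theorem}[Alon and Milman \cite{AM}]\label{PT3}
Let $y_1,\dots,y_s$ be unit vectors in a normed space, and let
$M:=\bE\|\sum_i\chi_iy_i\|$. Then some $\lfloor\sqrt s/(2^7M)\rfloor$ of them are
$16M$-equivalent to the unit vector basis of $\ell_\infty$ of that dimension. In
particular, all their signed sums have norm at most $16M$.
\end{Theorem}

{\bf Proof of Theorem~\ref{PT2}.}
If $c\eta L^{1/2-\eta}\le1$, one function suffices. Otherwise, by taking $c$
small, we may assume that $L^{1-2\eta}$ exceeds any given absolute constant.

Let $E$ be $X_N$ with the norm $\|f\|:=\max_j|f(\xi^j)|$. It is enough to find
the required number of elements with $\|f_i\|\ge1$ and
$\max_\pm\|\sum_i\pm f_i\|\le C/\eta$. Indeed, we then apply (\ref{I1}) and treat
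real and imaginary parts separately to get $\sum_i|f_i(\xi)|\le2CD/\eta$ on
$\Omega$. Normalization only decreases the $|f_i|$.

If Condition $\mathrm C(\lceil L\rceil)$ fails, there are $\lceil L\rceil$ such
elements. Otherwise Theorem~\ref{AT1} gives $E\in H(\theta,V_0)$ with
$\theta=1/(25\log_2\lceil L\rceil)$. Apply Lemma~\ref{BL3} with $D=1$ and
$l=\lfloor L/10\rfloor$, and then Lemma~\ref{BL1} with $\delta=L^{-2\eta}$. We
obtain $x_1,\dots,x_l\in K$ with $\sum_i\|x_i\|\ge a_0l$ which satisfy (\ref{B2})
with $\kappa\le C/\eta$.

The set $J:=\{i:\|x_i\|\ge a_0/2\}$ has at least $a_0l/2$ elements, so we may
assume that $\delta\#J\ge8$. By Chebyshev's inequality, the set
$I:=\{i\in J:\omega_i=1\}$ has at least $\delta\#J/2$ elements with probability
at least $1/2$. Hence for some such $\omega$ the average of
$\|\sum_i\omega_i\chi_ix_i\|$ over the signs is at most $16\kappa$. For this
$\omega$ the contraction principle gives
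$$
\bE\Bigl\|\sum_{i\in I}\chi_i\frac{x_i}{\|x_i\|}\Bigr\|\le\frac{32\kappa}{a_0}
\le\frac {C'}\eta,\qquad\#I\ge c'L^{1-2\eta},
$$
with absolute constants $c',C'>0$. Theorem~\ref{PT3} completes the proof. \qed

\medskip
{\bf 3. Remez-type inequalities.}
Kosov and Temlyakov \cite{KT} proved a Remez-type inequality with an absolute
constant for trigonometric polynomials with an arbitrary spectrum. The removed
set in their inequality has exponentially small measure. Such a restriction is
necessary for every subspace of finite cotype and every measure.

\begin{Corollary}\label{PC1}
Let $X_N$ and $A$ be as in Theorem~\ref{IT3}, let $\mu$ be a Borel probability
measure on $\Omega$, and let $0<\beta<1$. Suppose that
$\|f\|_\infty\le D\sup_{\Omega\setminus B}|f|$ for all $f\in X_N$ and all Borel
sets $B$ with $\mu(B)\le\beta$. Then, with an absolute constant $C$,
$$
\beta\le C\exp\Bigl(-\frac N{2(3AD)^q}\Bigr).
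$$
\end{Corollary}

\begin{proof}
If $\|f\|_\infty=1$, then $\mu\{|f|>1/(2D)\}>\beta$. So one of the four functions
$\pm\operatorname{Re}f$, $\pm\operatorname{Im}f$ exceeds $1/(3D)$ on a set of
measure greater than $\beta/4$. All these sets are preimages of half-spaces under
one continuous map $\Omega\to\R^{2N}$. By the $\e$-net theorem \cite{BEHW}, with
positive probability a sample of $CN\beta^{-1}\ln(e/\beta)$ independent points
meets every such preimage of measure greater than $\beta/4$. Hence
$m(X_N,3D)\le CN\beta^{-2}$, and Theorem~\ref{IT3} applies.
\end{proof}

\section{Some comments}
\label{C}

We first show that Theorem~\ref{IT3} is sharp.

\begin{Example}\label{CE1}
Let $1\le s\le N$. Split the coordinates of the real space $\ell_q^N$ into $s$
blocks of size at most $\lceil N/s\rceil$. For each block take a $1/2$-net in the
dual unit ball. The union $T$ of these nets satisfies
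\begin{equation}\label{C1}
\#T\le s\,5^{\lceil N/s\rceil},\qquad
\|x\|_q\le2s^{1/q}\max_{t\in T}|t(x)|.
\end{equation}
Let $\Omega$ be the dual unit ball of $\ell_q^N$, and let $X_N$ be the space of
linear functions on $\Omega$. It is isometric to $\ell_q^N$, so it has cotype $q$
with a constant independent of $N$. For $2\le D\le2N^{1/q}$ we take
$s=\lfloor(D/2)^q\rfloor$. For larger $D$ the $N$ coordinate vectors suffice.
Thus
$$
m(X_N,D)\le5N\exp\bigl(4N(2/D)^q\bigr)\qquad\forall D\ge2.
$$
\end{Example}

For an infinite dimensional real Banach space $X$, let $q(X)\in[2,\infty]$ be the
infimum of its cotypes. By \cite{MP}, $X$ contains $2$-isomorphic copies of
$\ell_{q(X)}^N$ for all $N$. Our results give two descriptions of this index.

\begin{Corollary}\label{CC1}
{\rm (i)} The index $q(X)$ is the infimum of the numbers $r\in[2,\infty)$ with
the following property: there is $V$ such that, for every $n$, the unit ball $K$
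of every $n$-dimensional subspace of $X$ contains a body $Q$ satisfying
{\rm(\ref{I3})} and $\vol K\le V^n\vol Q$. In particular, such an $r$ exists if
and only if $X$ has finite cotype.

{\rm (ii)} If $X\subset\cC(\Omega)$ and $q(X)<\infty$, then
$$
\liminf_{N\to\infty}\ \inf_{X_N\subset X}\frac{\ln m(X_N,D)}N
=D^{-q(X)+o(1)},\qquad D\to\infty.
$$
\end{Corollary}

\begin{proof}
(i) Every $r>q(X)$ has the property by Theorem~\ref{IT2}. Suppose that some
$r<q(X)$ has it. Put $q=q(X)$ if this index is finite, and $q=r+1$ otherwise. In
both cases $X$ contains $3$-isomorphic copies of all $\ell_q^N$. (In the second
case, embed $\ell_q^N$ into some $\ell_\infty^k$ first.) Transfer the functionals
(\ref{C1}) to these copies and apply Theorem~\ref{PT1}\,(ii) with
$\e=1/(12Vs^{1/q})$. Letting $N\to\infty$, we obtain
$(\ln5)/s\ge c(r,V)s^{-r/q}$. This is false for large $s$.

(ii) The lower bound follows from Theorem~\ref{IT3}, applied with each $q>q(X)$.
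For the upper bound, use (\ref{C1}) on a copy $X_N\subset X$ of $\ell_{q(X)}^N$.
By Carath\'eodory's theorem, each functional of norm at most $1$ on $X_N$ is a
convex combination of $N+1$ functionals $f\mapsto\pm f(\xi)$. So passing from
functionals to points of $\Omega$ costs only a factor $N+1$.
\end{proof}

Part (i) with $X=\ell_q$ shows that Theorem~\ref{IT2}\,(ii) fails for $r<q$. By
Lemma~\ref{UL1}, Theorem~\ref{IT2}\,(i) then fails for $2/q<\theta\le1$.

\begin{Example}\label{CE2}
This example is essentially known (cf.\ \cite{FJ}). Let $\Omega$ consist of $2N$
points. By Kashin's theorem \cite{Ka}, there is a subspace $X_N$ on which
$$
\sum_{\xi\in\Omega}|f(\xi)|\ge
c\sqrt N\Bigl(\sum_{\xi\in\Omega}|f(\xi)|^2\Bigr)^{1/2}\ge c\sqrt N\|f\|_\infty.
$$
Here $m=2N$, $D=1$, and $L$ is of order $N$. If $\|f_i\|_\infty=1$ and
$\sum_{i\le k}|f_i|\le R$, then summation over $\Omega$ gives $k\le CR\sqrt N$.
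So the exponent $1/2$ in Theorem~\ref{PT2} cannot be increased.

This also explains why Theorem~\ref{IT3} needs a different route. Cotype bounds
the dimension of a $CD$-isomorphic copy of $\ell_\infty^k$ by
$k\le(C\Gamma D)^q$. A general estimate $k\ge cL^\alpha$ must have
$\alpha\le1/2$. Together they give at best $D^{2q}$ in place of $D^q$.
\end{Example}

Some questions are left open. For $q=2$ the endpoint $\theta=2/q$ in
Theorem~\ref{IT2}\,(i) is the Bourgain--Milman theorem. Our proof does not reach
the endpoint, and we do not know whether it holds for $q>2$. We also do not know
whether the factor $q\ln(2\Gamma)$ in Theorem~\ref{IT3} is needed, or whether
Theorem~\ref{PT2} holds with $c\sqrt L$ functions and the bound $CD$.

\begin{thebibliography}{99}

\bibitem{AM} N. Alon and V.D. Milman, Embedding of $\ell_\infty^k$ in finite
dimensional Banach spaces, Israel J. Math. {\bf 45} (1983), 265--280.

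\bibitem{ABV} J. Arias-de-Reyna, K. Ball and R. Villa, Concentration of the
distances in finite dimensional normed spaces, Mathematika {\bf 45} (1998),
245--252.

\bibitem{BL} J. Bergh and J. L\"ofstr\"om, Interpolation Spaces. An Introduction,
Springer, 1976.

\bibitem{BEHW} A. Blumer, A. Ehrenfeucht, D. Haussler and M.K. Warmuth,
Learnability and the Vapnik--Chervonenkis dimension, J. ACM {\bf 36} (1989),
929--965.

\bibitem{Bo} J. Bourgain, Subspaces of $\ell^\infty_N$, arithmetical diameter and
Sidon sets, in: Probability in Banach Spaces V, Lecture Notes in Math.
{\bf 1153}, Springer, 1985, 96--127.

\bibitem{BM85} J. Bourgain and V.D. Milman, Dichotomie du cotype pour les espaces
invariants, C. R. Acad. Sci. Paris S\'er. I {\bf 300} (1985), 263--266.

\bibitem{BM87} J. Bourgain and V.D. Milman, New volume ratio properties for
convex symmetric bodies in $\R^n$, Invent. Math. {\bf 88} (1987), 319--340.

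\bibitem{DKT} F. Dai, E. Kosov and V. Temlyakov, A survey of sampling
discretization of integral and uniform norms, arXiv:2603.02459.

\bibitem{DPTT} F. Dai, A. Prymak, V.N. Temlyakov and S. Tikhonov, Integral norm
discretization and related problems, Russian Math. Surveys {\bf 74} (2019),
579--630.

\bibitem{FJ} T. Figiel and W.B. Johnson, Large subspaces of $\ell_\infty^n$ and
estimates of the Gordon--Lewis constant, Israel J. Math. {\bf 37} (1980), 92--112.

\bibitem{FLM} T. Figiel, J. Lindenstrauss and V.D. Milman, The dimension of
almost spherical sections of convex bodies, Acta Math. {\bf 139} (1977), 53--94.

\bibitem{GM} M. Gromov and V.D. Milman, Generalization of the spherical
isoperimetric inequality to uniformly convex Banach spaces, Compositio Math.
{\bf 62} (1987), 263--282.

\bibitem{J} R.C. James, Uniformly non-square Banach spaces, Ann. of Math.
{\bf 80} (1964), 542--550.

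\bibitem{Ka} B.S. Kashin, Diameters of some finite-dimensional sets and classes
of smooth functions, Izv. Akad. Nauk SSSR Ser. Mat. {\bf 41} (1977), 334--351.

\bibitem{KKT} B. Kashin, S. Konyagin and V. Temlyakov, Sampling discretization of
the uniform norm, Constr. Approx. {\bf 57} (2023), 663--694.

\bibitem{KT} E. Kosov and V. Temlyakov, Sampling discretization of the uniform
norm and applications, arXiv preprint, June 2023.

\bibitem{Ma} B. Maurey, Some deviation inequalities, Geom. Funct. Anal. {\bf 1}
(1991), 188--197.

\bibitem{MP} B. Maurey and G. Pisier, S\'eries de variables al\'eatoires
vectorielles ind\'ependantes et propri\'et\'es g\'eom\'etriques des espaces de
Banach, Studia Math. {\bf 58} (1976), 45--90.

\bibitem{Pi81} G. Pisier, Remarques sur un r\'esultat non publi\'e de B. Maurey,
S\'eminaire d'Analyse Fonctionnelle 1980--1981, Exp. V, \'Ecole Polytechnique.

\bibitem{Pi86} G. Pisier, Factorization of operators through $L_{p\infty}$ or
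$L_{p1}$ and non-commutative generalizations, Math. Ann. {\bf 276} (1986),
105--136.

\bibitem{Pi89} G. Pisier, The Volume of Convex Bodies and Banach Space Geometry,
Cambridge University Press, 1989.

\bibitem{ST} G. Schechtman and N. Tomczak-Jaegermann, Polylog dimensional
subspaces of $\ell_\infty^N$, arXiv:1812.03678.

\bibitem{SzT} S.J. Szarek and N. Tomczak-Jaegermann, Saturating constructions for
normed spaces, Geom. Funct. Anal. {\bf 14} (2004), 1352--1375.

\end{thebibliography}

\end{document}
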